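\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\dist}{dist}
\title[Sharp cutoff criteria]{Sharp Cutoff Criteria for Nonnegatively Curved Chains\\ and Discrete Wasserstein--Fisher Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

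\begin{document}

\begin{abstract}
We study the mixing window of a finite Markov chain with symmetric support and nonnegative Bakry--\'Emery curvature. If $\gamma$ is its spectral gap and $q$ its smallest jump rate, we prove that cutoff occurs whenever $\gamma\tmix/\log(2+1/(q\tmix))$ diverges. No degree bound, group structure, or logarithmic Sobolev inequality is assumed, and the logarithm is necessary. It follows that Peres's product condition is equivalent to cutoff on nonnegatively curved regular graphs whose degree is at most logarithmic in the volume. This extends a recent theorem for abelian groups, and the restriction on the degree is optimal. We also prove that the window estimates for curved diffusions hold for jump processes once the relaxation time $1/\gamma$ is replaced by $1/\gamma+1/q$. Finally, for the entropy flow in discrete Wasserstein--Fisher geometry, we show that the reaction term can take the place of curvature, and we determine the reaction strength that forces cutoff on all bounded-degree expanders.
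\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec:intro}

Curvature and entropy dissipation control the rate at which a Markov evolution approaches equilibrium \cite{BGL,EM}. Zhang and Zhang \cite{ZZ} recently compared the two for a graph metric that combines transport with a Fisher reaction. Decay rates do not, however, describe the shape of the convergence. The central question about that shape is whether there is \emph{cutoff}: an abrupt fall of the distance to equilibrium from almost one to almost zero.

Peres \cite{Peres} proposed that cutoff should be governed by the \emph{product condition}, which asks that the spectral gap times the mixing time diverge. The condition is necessary for reversible chains, but it is not sufficient in general \cite[Chapter~18]{LP}. Salez \cite{SalezDiff} proved that it is sufficient for diffusions of nonnegative curvature. His proof uses the chain rule, and its discrete versions lose a factor that grows with the degree. Blachar, Hermon, and Salez \cite{BHS} removed that loss for sparse walks on abelian groups.

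This paper removes it for nonnegatively curved chains in general. The only remaining obstruction is the presence of jumps whose individual rates are very small compared with the inverse mixing time, and we determine the exact order of that obstruction.

\subsection{The model}
Let $X$ be a finite set with at least two points, and let
\[
 \cL f(x)=\sum_{y\ne x}Q(x,y)\,(f(y)-f(x))
\]
be an irreducible Markov generator, with semigroup $P_t=e^{t\cL}$ and invariant probability $\pi$. We always assume \emph{symmetric support}: $Q(x,y)>0$ if and only if $Q(y,x)>0$. In that case we write $x\sim y$. Reversibility is assumed only where stated. Put
\[
 q=\min_{x\sim y}Q(x,y),\qquad
 \Gamma(f,g)(x)=\frac12\sum_yQ(x,y)(f(y)-f(x))(g(y)-g(x)),
\]
and $\Gamma(f)=\Gamma(f,f)$. The gap $\gamma$ is the largest constant such that $\gamma\Var_\pi(f)\le\pi(\Gamma(f))$ for all $f$. Thus $P_t$ contracts centered functions in $L^2(\pi)$ by the factor $e^{-\gamma t}$.

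For $\kappa\ge0$, the Bakry--\'Emery condition $\CD(\kappa,\infty)$ is
\begin{equation}\label{eq:CD}
 \cL\Gamma(f)-2\Gamma(f,\cL f)\ge2\kappa\Gamma(f)\qquad\text{for all }f.
\end{equation}
It is equivalent to the gradient estimate
\begin{equation}\label{eq:GE}
 \Gamma(P_tf)\le e^{-2\kappa t}P_t\Gamma(f)\qquad\text{for all }f\text{ and }t\ge0.
\end{equation}
For reversible chains, \eqref{eq:CD} is the integrated Bochner inequality of \cite{EM} with the arithmetic mean in place of the logarithmic mean; see \cite{KLMP}. Our curvature hypothesis is always \eqref{eq:CD}.

Write $d_o(t)=\|P_t(o,\cdot)-\pi\|_{\TV}$, and define
\[
 t(\eps)=\inf\{t\ge0:\max_od_o(t)\le\eps\},\qquad
 \tmix=t(1/4),\qquad W(\eps)=t(\eps)-t(1-\eps).
\]
A sequence of chains has cutoff if $W(\eps)/t(\eps)\to0$ for every $\eps\in(0,1/2)$. It satisfies the product condition if $\gamma\tmix\to\infty$. The index of the sequence is omitted.

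\subsection{The cutoff criterion}
\begin{theorem}[Sharp criterion]\label{thm:criterion}
Assume $\CD(0,\infty)$. For $\eps\in(0,1/2)$, the window $W=W(\eps)$ satisfies
\begin{equation}\label{eq:main}
 \gamma W\le42\,\log\Bigl(2+\frac1{qW}\Bigr)\exp\Bigl(\frac{384\,t(\eps)}{\eps W}\Bigr).
\end{equation}
Consequently, a sequence of such chains has cutoff whenever
\begin{equation}\label{eq:criterion}
 \frac{\gamma\tmix}{\log\bigl(2+1/(q\tmix)\bigr)}\longrightarrow\infty.
\end{equation}
There is a sequence of reversible $\CD(0,\infty)$ chains without cutoff for which $\gamma\tmix\to\infty$ and the ratio in \eqref{eq:criterion} is bounded away from zero.
\end{theorem}

Neither the degree nor the size of $X$ appears in \eqref{eq:main}. When $q\tmix$ is bounded below, \eqref{eq:criterion} is exactly the product condition. Curvature forces this lower bound for sparse chains. To state this, put
\[
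 \Delta=\frac1q\sum_{x\sim y}\pi(x)Q(x,y),\qquad \Ent(\pi)=\sum_x\pi(x)\log\frac1{\pi(x)},
\]
where the first sum runs over ordered pairs. For simple random walk on a regular graph, $\Delta$ is the degree and $\Ent(\pi)=\log|X|$.

\begin{theorem}[The product condition characterizes cutoff]\label{thm:product}
Consider a sequence of reversible $\CD(0,\infty)$ chains satisfying either of the following conditions:
\begin{enumerate}
\item $q\tmix$ is bounded away from zero;
\item $\Ent(\pi)\ge1$ and $\Delta=O(\Ent(\pi))$.
\end{enumerate}
Then the sequence has cutoff if and only if $\gamma\tmix\to\infty$.
\end{theorem}

In particular, the equivalence holds for all nonnegatively curved regular graphs of degree $O(\log|X|)$. This range is optimal. Indeed, \cite{BHS} constructs abelian Cayley graphs, with degrees arbitrarily close to logarithmic, that satisfy the product condition and have no cutoff.

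\subsection{Sharp windows and the Fisher reaction}
A second argument gives the optimal width of the window when $q$ is at least of order $\gamma$.

\begin{theorem}[Diffusive window]\label{thm:window}
Assume $\CD(\kappa,\infty)$ with $\kappa\ge0$, and put $\tau=1/\gamma+1/q$. For $\eps\in(0,1/2)$,
\begin{equation}\label{eq:window}
 W(\eps)\le C_\eps\Bigl(\tau+\sqrt{\tau\min\{t(1-\eps),1/\kappa\}}\Bigr),
\end{equation}
where $C_\eps$ depends only on $\eps$. If $\kappa>0$, then $W(\eps)\le C'_\eps(1/\kappa+1/q)$.
\end{theorem}

Formally setting $q=\infty$ gives the estimates for diffusions in \cite[Theorems~1 and~2]{SalezDiff}, up to the dependence on $\eps$. Our proofs of \eqref{eq:main} and \eqref{eq:window} also apply to the mixing times from any fixed initial state.

The last result concerns the flow of \cite{ZZ}. Let $L$ be the positive Laplacian of a connected weighted graph on $N$ vertices, with weights $w_{ij}$ and gap $\gamma$. For a positive probability $\rho$, put $h_i=\log(N\rho_i)$ and $H=\sum_i\rho_ih_i$. The Wasserstein--Fisher entropy flow is
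\begin{equation}\label{eq:flow}
 \dot\rho_i=-(L\rho)_i-\lambda\rho_i(h_i-H),\qquad\lambda\ge0.
\end{equation}
Define its mixing times and window $W_\lambda(\eps)$ as above, using the supremum over positive initial probabilities. At $\lambda=0$ these are the usual quantities.

\begin{theorem}[Reaction in place of curvature]\label{thm:fisher}
For every connected weighted graph, $\lambda>0$, and $\eps\in(0,1/2)$,
\begin{equation}\label{eq:fisher}
 W_\lambda(\eps)\le\frac1{\gamma\eps^3}+\frac1{\sqrt{\gamma\lambda\eps^3}}.
\end{equation}
On every sequence of unweighted bounded-degree expanders, \eqref{eq:flow} has cutoff if $\lambda\le1$ and $\lambda(\log N)^2\to\infty$. There is such a sequence on which it has no cutoff whenever $\lambda(\log N)^2\to0$.
\end{theorem}

\subsection{Relation to earlier work}
Salez \cite{SalezJEMS} first deduced cutoff from nonnegative curvature. For chains with total jump rate at most one, his criterion is $\tmix\gg(\gamma^{-1}\log(1/q))^2$. It also applies to Ollivier curvature, and Okamura \cite{Okamura} studied it without symmetric support. Pedrotti and Salez \cite{PS} adapted the diffusion argument of \cite{SalezDiff} through an approximate chain rule, whose cost is the Lipschitz constant of the logarithm of the heat kernel. Their resulting criterion uses the modified logarithmic Sobolev constant and retains a factor that grows with the degree. It covers some dense chains, such as random transpositions, that \eqref{eq:criterion} does not.

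The closest result is that of Blachar, Hermon, and Salez \cite{BHS}. They prove that cutoff and the product condition are equivalent for walks on abelian groups with $1/q=O(\log|X|)$, using a Poincar\'e inequality for Poisson distributions. Theorem~\ref{thm:product} contains the reversible case of this equivalence and requires no algebraic structure. Their theorem also treats nonreversible walks and gives a sharp window, and we do not recover those parts in general.

The nonlinear equation in Section~\ref{sec:window}, its gradient bound, and its comparison with the heat flow go back to M\"unch \cite{Munch}. Guo, Huang, and Huang \cite{GHH} adapted that method to $\CD(0,\infty)$ to prove volume doubling. The time-weighted estimate we use is a discrete form of Hamilton's gradient estimate \cite{Hamilton}.

The proof of \eqref{eq:fisher} follows the entropy--varentropy argument of \cite{SalezDiff}. It applies because the Fisher dissipation in \cite{ZZ} is the varentropy.

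\subsection{Proof strategy and scope}
The curvature arguments just described estimate the varentropy of the heat kernel. We work instead with the probability $u$ of reaching a small set at a later time. If the window is wide, $u$ is of order one on one part of the law of the chain and extremely small on another.

The function $\log(1/u)$ can have large jumps, but the reverse local Poincar\'e inequality shows that, up to an additive constant, it at most doubles along an edge. A suitably shifted $\log\log(1/u)$ therefore has bounded jumps. Along the chain it is a submartingale whose drift controls its carr\'e du champ. The local Poincar\'e inequality then bounds its variance by a multiple of its range, whereas a wide window makes the variance comparable to the square of the range. This proves Theorem~\ref{thm:criterion}.

For Theorem~\ref{thm:window}, we construct a function with small gradient and large range by alternating a nonlinear flow with a stretching of its lowest values. We make no claim for the logarithmic-mean curvature or for Ollivier curvature.

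\section{Local inequalities and small sets}\label{sec:prelim}

\subsection{Consequences of the gradient estimate}
The first assertion below is classical; see \cite{BGL}.

\begin{lemma}[Local Poincar\'e inequalities]\label{lem:local}
Assume $\CD(\kappa,\infty)$ with $\kappa\ge0$. For all $f$, $x$, and $t\ge0$,
\begin{equation}\label{eq:local}
 2t\,\Gamma(P_tf)(x)\le\Var_{P_t(x,\cdot)}(f)\le2\min\{t,1/(2\kappa)\}\,P_t\Gamma(f)(x).
\end{equation}
If $0\le g\le1$, $t>0$, and $u=P_tg$, then
\begin{equation}\label{eq:neighbor}
 |u(x)-u(y)|\le\sqrt{u(y)/(qt)}\qquad(x\sim y).
\end{equation}
\end{lemma}
\begin{proof}
The derivative of $s\mapsto P_s[(P_{t-s}f)^2]$ is $2P_s\Gamma(P_{t-s}f)$. By \eqref{eq:GE}, it lies between $2\Gamma(P_tf)$ and $2e^{-2\kappa(t-s)}P_t\Gamma(f)$. Integration gives \eqref{eq:local}. At the vertex $y$, the left inequality gives
\[
 qt\,(u(x)-u(y))^2\le2t\,\Gamma(u)(y)\le P_t(g^2)(y)\le u(y).\qedhere
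\]
\end{proof}

\begin{remark}[Conjugacy-invariant walks]\label{rem:groups}
Suppose that $X$ is a group and $Q(x,xs)$ depends only on the conjugacy class of $s$. Then each operator $f\mapsto f(\,\cdot\,s)-f$ commutes with $P_t$. Jensen's inequality gives \eqref{eq:GE} with $\kappa=0$. This includes all walks on abelian groups.
\end{remark}

\subsection{What a wide window produces}
Fix $o\in X$ and write $\mu_t=P_t(o,\cdot)$. Recall that $d_o$ is nonincreasing.

\begin{lemma}[A small target]\label{lem:target}
If $d_o(t+s)\ge\eps$, there is a function $g:X\to[0,1]$ such that
\[
 \pi(g)\le e^{-\gamma s},\qquad P_tg(o)\ge\eps.
\]
\end{lemma}
\begin{proof}
Choose $A\subset X$ with $\mu_{t+s}(A)-\pi(A)\ge\eps$, and set $g=(P_s\mathbf 1_A-\pi(A))_+$. Then $P_tg(o)\ge\eps$, and $\pi(g)\le\|P_s\mathbf 1_A-\pi(A)\|_{L^2(\pi)}\le e^{-\gamma s}$.
\end{proof}

We use two further elementary facts. If $d_o(t)\le1-\eps$, then
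\begin{equation}\label{eq:overlap}
 \mu_t(A)\ge\eps-\pi(X\setminus A)\qquad(A\subset X).
\end{equation}
If $\delta>0$ and each of the events $\{F\le\alpha\}$ and $\{F\ge\alpha+\delta\}$ has probability at least $p$, then
\begin{equation}\label{eq:twosets}
 \Var(F)\ge p\delta^2/2.
\end{equation}

\section{A submartingale with bounded jumps and the cutoff criterion}\label{sec:criterion}

\subsection{The iterated logarithm}
\begin{lemma}[Drift controls the gradient]\label{lem:drift}
Assume $\CD(0,\infty)$. Let $0\le g\le1$, $s>0$, and $0<a\le1$. Put
\[
 B=21\Bigl(2+\frac1{qs}\Bigr),\qquad F_r=\log\log\frac{B}{a+P_rg}.
\]
Then, for every $r\ge s$,
\[
 \cL F_r-\partial_rF_r\ge\tfrac12\Gamma(F_r).
\]
\end{lemma}
\begin{proof}
Write $U=a+P_rg\le2$ and $z=\log(B/U)\ge\log21>3$. For $x\sim y$, \eqref{eq:neighbor} gives
\[
 U(x)\le\bigl(\sqrt2+(qs)^{-1/2}\bigr)\sqrt{U(y)}.
\]
Hence $U(x)^2\le BU(y)$, which says that $z(y)\le2z(x)$. By symmetry, the increment $\xi=F_r(y)-F_r(x)$ satisfies $|\xi|\le\log2<1$.

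We have $\partial_rF_r=-\cL U/(zU)$ and $U(y)/U(x)=\exp(-z(x)(e^\xi-1))$. Therefore
\[
 (\cL F_r-\partial_rF_r)(x)=\sum_yQ(x,y)\,\psi\bigl(F_r(y)-F_r(x)\bigr),
 \qquad
 \psi(\xi)=\xi+\frac{e^{-z(e^\xi-1)}-1}{z},
\]
where $z=z(x)$. Now $\psi(0)=0$ and
\[
 \psi'(\xi)=1-\exp\bigl(\xi-z(e^\xi-1)\bigr).
\]
For $0\le\xi\le1$, the exponent is at most $-\xi$, so $\psi'(\xi)\ge1-e^{-\xi}\ge\xi/2$. For $-1\le\xi\le0$, we have $1-e^\xi\ge|\xi|/2$. The exponent is then at least $|\xi|/2$, so $-\psi'(\xi)\ge|\xi|/2$. Thus $\psi(\xi)\ge\xi^2/4$ on $[-1,1]$, and summing over $y$ proves the claim.
\end{proof}

\subsection{The two-time estimate}
\begin{proposition}\label{prop:twotime}
Assume $\CD(0,\infty)$, and let $\eps\in(0,1/2)$. Suppose that $0\le t_0<t_1$ satisfy $d_o(t_0)\le1-\eps$ and $d_o(t_1)\ge\eps$. Then $W=t_1-t_0$ satisfies
\[
 \gamma W\le42\,\log\Bigl(2+\frac1{qW}\Bigr)\exp\Bigl(\frac{384\,t_1}{\eps W}\Bigr).
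\]
\end{proposition}
\begin{proof}
Put $s=W/3$ and $a=e^{-\gamma s/2}$. Lemma~\ref{lem:target} provides $g:X\to[0,1]$ with
\[
 \pi(g)\le a^2,\qquad P_{t_0+2s}g(o)\ge\eps.
\]
Let $B$ and $F$ be as in Lemma~\ref{lem:drift}, and set
\[
 b=\log B,\qquad D=\log\Bigl(1+\frac{\gamma s}{2b}\Bigr).
\]
We claim that $D\le384\,t_1/(\eps W)$. Suppose otherwise. Then $D>384/\eps$, and $\gamma s/2\ge D$ implies $a\le\eps/2$.

For $r\in[t_0,t_0+s]$, define
\[
 u_r=P_{t_0+2s-r}\,g,\qquad G_r=F_{t_0+2s-r}-\log b.
\]
Since $a\le a+u_r\le2$, we have
\begin{equation}\label{eq:range}
 -\log2\le G_r\le D.
\end{equation}
Lemma~\ref{lem:drift} applies because $t_0+2s-r\ge s$. Together with \eqref{eq:local}, it gives
\begin{equation}\label{eq:growth}
 \frac{\mathrm d}{\mathrm dr}\mu_r(G_r)\ge\frac12\mu_r(\Gamma(G_r))\ge\frac{\Var_{\mu_r}(G_r)}{4t_1}.
\end{equation}

\emph{Low values.} Since $\mu_r(u_r)\ge\eps$ and $u_r\le1$, the event $\{u_r\ge\eps/2\}$ has $\mu_r$-probability at least $\eps/2$. On this event,
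\[
 G_r\le\log\bigl(1+b^{-1}\log(2/\eps)\bigr)\le\log(2/\eps)\le D/4.
\]

\emph{High values.} Since $\pi(u_r)\le a^2$, Markov's inequality gives $\pi(u_r>a)\le a\le\eps/2$. By \eqref{eq:overlap}, the event $\{u_r\le a\}$ has $\mu_r$-probability at least $\eps/2$. On this event,
\[
 G_r\ge\log\frac{b+\gamma s/2-\log2}{b}\ge D-\log2\ge3D/4.
\]

By \eqref{eq:twosets}, $\Var_{\mu_r}(G_r)\ge\eps D^2/16$ throughout the interval. Integrating \eqref{eq:growth} and using \eqref{eq:range}, we obtain
\[
 \frac{s\,\eps D^2}{64\,t_1}\le D+\log2\le2D.
\]
Thus $D\le384\,t_1/(\eps W)$, a contradiction. This proves the claim.

Finally, $\gamma W=6b(e^D-1)$ and $b=\log(42+63/(qW))\le7\log(2+1/(qW))$.
\end{proof}

\begin{proof}[Proof of the estimate and the criterion in Theorem~\ref{thm:criterion}]
Take $t_0=t(1-\eps)$ and $t_1=t(\eps)$. Since $\max_od_o(0)\ge1/2$, continuity gives $t_0<t_1$ and a state $o$ with $d_o(t_1)=\eps$. Proposition~\ref{prop:twotime} yields \eqref{eq:main}.

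If cutoff fails, there are $\eps\le1/4$ and $\delta\in(0,1)$ such that, along a subsequence, $W(\eps)\ge\delta t(\eps)\ge\delta\tmix$. Then \eqref{eq:main} gives
\[
 \delta\gamma\tmix\le42\,e^{384/(\eps\delta)}\log\Bigl(2+\frac1{\delta q\tmix}\Bigr),
\]
which is incompatible with \eqref{eq:criterion}.
\end{proof}

\begin{remark}[A weaker hypothesis]
Curvature was used only through \eqref{eq:local}. Suppose instead that $\Gamma(P_tf)\le KP_t\Gamma(f)$ for all $f$ and $t\le t_1$. The same proof gives Proposition~\ref{prop:twotime} with $q/K$ in place of $q$ and $384K$ in place of $384$.
\end{remark}

\subsection{The logarithm is necessary}
We use the rank-one perturbation due to Pak; see \cite[Chapter~18]{LP}.

\begin{proof}[Proof of the last assertion of Theorem~\ref{thm:criterion}]
By the Alon--Roichman theorem \cite{AR}, there is an integer $C$ with the following property. For all large $n$, some list of $Cn$ elements of $\mathbb Z_2^n$ defines a walk of total rate one with gap at least $1/2$. Let $d^0(t)$ be its distance to equilibrium.

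Choose $c>0$ such that $\sum_{j\le2cn}\binom{Cn}j\le2^{n/2}$ for all large $n$. With probability tending to one, the walk makes at most $2cn$ jumps by time $cn$. Hence $d^0(cn)\to1$.

Now add jumps to a uniform point at rate $3/(cn)$. The new chain is reversible and satisfies $\CD(0,\infty)$ by Remark~\ref{rem:groups}. Its distance to equilibrium is $e^{-3t/(cn)}d^0(t)$, which tends to $e^{-s}$ at time $t=scn/3$ for $0<s\le3$. There is therefore no cutoff, and $\tmix$ is of order $n$. Since $\gamma\ge1/2$ and $q\ge3\cdot2^{-n}/(cn)$, the numerator in \eqref{eq:criterion} is at least of order $n$ and the denominator is at most of order $n$.
\end{proof}

\section{Sparse chains and the product condition}\label{sec:sparse}

The neighbor estimate \eqref{eq:neighbor} also limits the rate at which a chain can forget its initial state. We write $\KL$ for relative entropy.

\begin{proposition}[Sparse chains mix slowly]\label{prop:slow}
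For a reversible $\CD(0,\infty)$ chain with $\Ent(\pi)\ge1$,
\[
 q\tmix+4\sqrt{q\tmix}\ge\frac{\Ent(\pi)}{2\Delta}.
\]
\end{proposition}
\begin{proof}
Let $x\sim y$ and $t>0$, and put $\beta=1+(qt)^{-1/2}$. By \eqref{eq:neighbor},
\[
 P_t(x,A)^2\le\beta^2P_t(y,A)\qquad(A\subset X).
\]
Apply this to $A=\{o:P_t(x,o)>e^vP_t(y,o)\}$. Since $P_t(y,A)\le e^{-v}P_t(x,A)$, we get $P_t(x,A)\le\beta^2e^{-v}$. Integration over $v\ge0$ gives
\begin{equation}\label{eq:KL}
 \KL\bigl(P_t(x,\cdot)\,\|\,P_t(y,\cdot)\bigr)\le1+2\log\beta\le1+2(qt)^{-1/2}.
\end{equation}

Define
\[
 M(t)=\sum_o\pi(o)\KL\bigl(P_t(o,\cdot)\,\|\,\pi\bigr),
\]
so that $M(0)=\Ent(\pi)$. By reversibility, the density of $P_t(o,\cdot)$ is
\[
 f_t^o(x)=\frac{P_t(o,x)}{\pi(x)}=\frac{P_t(x,o)}{\pi(o)}.
\]
Differentiating the entropy, we find
\begin{align*}
 -M'(t)&=\sum_o\sum_{x\sim y}\pi(o)P_t(o,x)Q(x,y)\log\frac{f_t^o(x)}{f_t^o(y)}\\
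 &=\sum_{x\sim y}\pi(x)Q(x,y)\KL\bigl(P_t(x,\cdot)\,\|\,P_t(y,\cdot)\bigr).
\end{align*}
Hence \eqref{eq:KL} gives
\begin{equation}\label{eq:Mlower}
 \Ent(\pi)-M(t)\le\Delta\bigl(qt+4\sqrt{qt}\bigr).
\end{equation}

On the other hand, $f=f_t^o$ is at most $1/\pi(o)$, so
\[
 f\log f\le(f-1)_+\bigl(1+\log(1/\pi(o))\bigr).
\]
The $\pi$-mean of $(f-1)_+$ is $d_o(t)$. It follows that
\[
 M(\tmix)\le\tfrac14(1+\Ent(\pi))\le\tfrac12\Ent(\pi).
\]
Substitute this into \eqref{eq:Mlower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
By Proposition~\ref{prop:slow}, condition (2) implies condition (1). Under (1), the denominator in \eqref{eq:criterion} is bounded, so the product condition implies cutoff.

The converse is standard. Testing against an eigenfunction gives $\max_od_o(t)\ge e^{-\gamma t}/2$, and hence $\gamma t(\eps)\ge\log(1/(2\eps))$. Under cutoff, $t(\eps)/\tmix\to1$ for every $\eps$, so $\gamma\tmix\to\infty$.
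\end{proof}

\section{A nonlinear flow and the diffusive window}\label{sec:window}

\subsection{Gradient and comparison estimates}
We include a proof of the properties of M\"unch's flow that we need.

\begin{lemma}[Nonlinear smoothing]\label{lem:flow}
Assume $\CD(0,\infty)$. Let $-R\le v_0\le0$ and $\Gamma(v_0)\le q/4$. Then the equation
\[
 \partial_tv=\cL v+\Gamma(v)
\]
has a global solution, and for $t>0$,
\[
 -R\le v_t\le0,\qquad\Gamma(v_t)\le\frac Rt,\qquad
 e^{v_t/2}\ge P_te^{v_0/2},\qquad e^{2v_t}\le P_te^{2v_0}.
\]
\end{lemma}
\begin{proof}
As long as $\Gamma(v)\le q/2$, the increments of $v$ along edges are at most one in absolute value. The operator
\[
 \cL_vf=\cL f+2\Gamma(v,f)
\]
is then a Markov generator, with rates $Q(x,y)(1+v(y)-v(x))$. By \eqref{eq:CD},
\[
 \partial_t\Gamma(v)=2\Gamma(v,\cL v)+2\Gamma(v,\Gamma(v))\le\cL_v\Gamma(v).
\]
The maximum principle and continuity show that $\Gamma(v)\le q/4$ throughout the interval of existence. Since $\partial_tv=\cL_{v/2}v$, the solution remains in $[-R,0]$ and is global.

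We also have $\partial_tv=\cL_vv-\Gamma(v)$. Consequently,
\[
 (\partial_t-\cL_v)\bigl(t\Gamma(v)+v\bigr)\le0,
\]
and so $t\Gamma(v_t)\le-v_t\le R$.

Finally, write $\xi=v(y)-v(x)$. Then
\[
 (\partial_t-\cL)e^{\alpha v}(x)=e^{\alpha v(x)}\sum_yQ(x,y)\bigl[1+\alpha(\xi+\xi^2/2)-e^{\alpha\xi}\bigr].
\]
For $\alpha=2$, the bracket is $(1+\xi)^2-e^{2\xi}\le0$. For $\alpha=1/2$, it is $1+\xi/2+(\xi/2)^2-e^{\xi/2}\ge0$. Comparison with the linear flow completes the proof.
\end{proof}

\subsection{Doubling the range at fixed gradient}
Fix $\eps\in(0,1/2)$. Choose $R_0=R_0(\eps)\ge16\log(8/\eps)$ so large that
\begin{equation}\label{eq:R0}
 \sum_{j\ge0}e^{-2^jR_0/4}\le\frac\eps4,\qquad
 e^{-3R/2}+\frac{4R}\eps e^{-R/2}\le\frac\eps2\quad\text{for all }R\ge R_0.
\end{equation}
With $\tau=1/\gamma+1/q$, put
\[
 \sigma=\frac1{144\,\tau},\qquad R_k=2^kR_0,\qquad
 s_0=\frac{2R_0^2}{\eps^2\sigma},\qquad s_{k+1}=s_k+\frac{R_{k+1}}\sigma.
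\]

\begin{lemma}[A separating function]\label{lem:doubling}
Assume $\CD(0,\infty)$, and let $0\le g\le1$. For every $k\ge0$, there is $v^k:X\to[-R_k,0]$ such that $\Gamma(v^k)\le\sigma$ and
\begin{align}
 e^{v^k/2}&\ge P_{s_k}g-\frac\eps2-\sum_{j<k}e^{-R_j/4},\label{eq:top}\\
 e^{2v^k}&\le e^{-2R_k}+\frac{2^{k+2}}\eps P_{s_k}g.\label{eq:bottom}
\end{align}
\end{lemma}
\begin{proof}
Let $u=P_{s_0}g$. By \eqref{eq:local}, $\Gamma(u)\le1/(8s_0)$. Define $v^0$ to be $-R_0$ where $u\le\eps/4$, zero where $u\ge\eps/2$, and affine in $u$ in between. Then
\[
 \Gamma(v^0)\le(4R_0/\eps)^2/(8s_0)=\sigma.
\]
Both \eqref{eq:top} and \eqref{eq:bottom} follow directly for $k=0$.

Suppose that $v=v^k$ has been constructed, and write $R=R_k$. Let $\Psi:[-R,0]\to[-2R,0]$ equal $-2R$ on $[-R,-3R/4]$, equal the identity on $[-R/2,0]$, and be affine in between. It is $6$-Lipschitz and lies below the identity. In particular,
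\[
 \Gamma(\Psi(v))\le36\sigma\le q/4.
\]
Since $\Psi(v)=v$ wherever $v\ge-R/2$, we have
\begin{equation}\label{eq:stretch-top}
 e^{\Psi(v)/2}\ge e^{v/2}-e^{-R/4}.
\end{equation}

Put $\varphi=2^{k+2}P_{s_k}g/\eps$. Where $v>-3R/4$, we have $e^{2v}\ge2e^{-2R}$, so \eqref{eq:bottom} gives $e^{2\Psi(v)}\le e^{2v}\le2\varphi$. Elsewhere, $\Psi(v)=-2R$. Thus
\begin{equation}\label{eq:stretch-bottom}
 e^{2\Psi(v)}\le e^{-4R}+2\varphi.
\end{equation}

Let $v^{k+1}$ be the solution of Lemma~\ref{lem:flow} at time $2R/\sigma$, started from $\Psi(v)$. It takes values in $[-2R,0]$ and satisfies $\Gamma(v^{k+1})\le\sigma$. The two comparison inequalities turn \eqref{eq:stretch-top} and \eqref{eq:stretch-bottom} into \eqref{eq:top} and \eqref{eq:bottom} for $k+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
Put $t_0=t(1-\eps)$ and $T=\min\{t_0,1/\kappa\}$. Let $k\ge0$ be the least integer such that
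\[
 R_k^2>2048\,\sigma T/\eps,
\]
and write $R=R_k$. We claim that $W(\eps)<s_k+R/\gamma$.

Otherwise, some state $o$ satisfies $d_o(t_0+s_k+R/\gamma)\ge\eps$. Lemma~\ref{lem:target} provides $g$ with
\[
 \pi(g)\le e^{-R},\qquad P_{t_0+s_k}g(o)\ge\eps.
\]
Let $v=v^k$ be the function of Lemma~\ref{lem:doubling}, and let $\mu=P_{t_0}(o,\cdot)$.

By \eqref{eq:top} and \eqref{eq:R0}, $\mu(e^{v/2})\ge\eps/4$. Since $v\le0$, the event $\{e^{v/2}\ge\eps/8\}$ has $\mu$-probability at least $\eps/8$. On it, $v\ge-2\log(8/\eps)\ge-R/8$.

By \eqref{eq:bottom}, Markov's inequality, and $2^k\le R$,
\[
 \pi(v>-R/4)\le e^{R/2}\Bigl(e^{-2R}+\frac{4R}\eps e^{-R}\Bigr)\le\frac\eps2.
\]
Hence $\mu(v\le-R/4)\ge\eps/2$ by \eqref{eq:overlap}. Now \eqref{eq:twosets} and \eqref{eq:local} give
\[
 \frac{\eps R^2}{1024}\le\Var_\mu(v)\le2\sigma T,
\]
contrary to the choice of $k$. This proves the claim.

We have $s_k+R/\gamma\le s_0+3R/\sigma$ and $R\le R_0+2\sqrt{2048\,\sigma T/\eps}$, which gives \eqref{eq:window}. If $\kappa>0$, letting $t\to\infty$ in \eqref{eq:local} shows that $\gamma\ge\kappa$. The last assertion follows.
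\end{proof}

\section{Cutoff from the Fisher reaction}\label{sec:fisher}

\subsection{A window estimate on every graph}
By \cite[Proposition~6.1]{ZZ}, the flow \eqref{eq:flow} has global positive solutions, and
\begin{equation}\label{eq:dissipation}
 -\dot H=\sum_{\{i,j\}}w_{ij}(\rho_i-\rho_j)(h_i-h_j)+\lambda\Var_\rho(h).
\end{equation}

\begin{proof}[Proof of \eqref{eq:fisher}]
Let $\pi$ be uniform and put $\delta(t)=\|\rho_t-\pi\|_{\TV}$. Each pair $\{i,j\}$ contributes to \eqref{eq:flow} a flux from the larger coordinate to the smaller one. A set $A$ maximizing $\rho(A)-\pi(A)$ satisfies $\rho_i\ge\rho_j$ for $i\in A$ and $j\notin A$. Hence $\delta$ is nonincreasing.

The first term on the right of \eqref{eq:dissipation} is at least
\[
 4\sum_{\{i,j\}}w_{ij}(\sqrt{\rho_i}-\sqrt{\rho_j})^2
 \ge4\gamma\Bigl[1-\Bigl(\sum_i\sqrt{\rho_i/N}\Bigr)^2\Bigr]\ge4\gamma\delta^2.
\]
For the second term we use a form of the reverse Pinsker inequality of \cite{SalezJEMS}. Let $\chi=\min\{1,e^{-h}\}$. Under $\rho$, the mean of $\chi$ is $1-\delta$, its variance is at most $1-\delta$, and the mean of $\chi h$ is at most one. Therefore
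\[
 (1-\delta)H-1\le-\Cov_\rho(\chi,h)\le\sqrt{(1-\delta)\Var_\rho(h)}.
\]
While $\eps\le\delta\le1-\eps$, it follows that
\[
 -\dot H\ge4\gamma\eps^2+\lambda\eps\,(H-1/\eps)_+^2.
\]
Since $H\ge0$, this period lasts at most
\[
 \int_0^\infty\frac{\mathrm dH}{4\gamma\eps^2+\lambda\eps\,(H-1/\eps)_+^2}
 \le\frac1{\gamma\eps^3}+\frac1{\sqrt{\gamma\lambda\eps^3}}.
\]
The bound is uniform in the initial probability, which proves \eqref{eq:fisher}.
\end{proof}

\subsection{The threshold on expanders}
\begin{proof}[Proof of the remaining assertions of Theorem~\ref{thm:fisher}]
Let $k\ge3$ bound the degrees. Assume first that $\lambda\le1$ and $\lambda(\log N)^2\to\infty$. By \eqref{eq:fisher}, $W_\lambda(\eps)=O_\eps(\lambda^{-1/2})$. It therefore suffices to show, for every fixed $A$, that some solution has distance tending to one at time $T=A\lambda^{-1/2}$.

Fix a vertex $o$, and put $r_i=\dist(o,i)$ and $\Phi=e^A\log(2k)$. Solve
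\[
 \dot u_i=-(Lu)_i-\lambda u_i\log u_i,\qquad u_i(0)=e^{-\Phi r_i}.
\]
Then $\rho=u/\sum_iu_i$ solves \eqref{eq:flow}. The system for $u$ is cooperative, so it obeys the comparison principle. In particular $u\le1$, and $\sum_iu_i$ is nondecreasing and at least one. Direct substitution shows that
\[
 \bar u_i(t)=\exp\bigl(ke^\Phi t-\Phi e^{-\lambda t}r_i\bigr)
\]
is a supersolution. Since $\lambda T\le A$, we obtain
\[
 \rho_i(T)\le e^{ke^\Phi T}(2k)^{-r_i}.
\]
Let $m=\lfloor\log N/(2\log k)\rfloor$. The ball of radius $m$ about $o$ has $o(N)$ vertices. The mass outside it is at most $e^{ke^\Phi T}2^{-m}$, which tends to zero because $T=o(\log N)$. This proves cutoff.

For the converse, note that $\sum_i\rho_i|h_i-H|\le2\log N$. By Duhamel's formula, the solutions with parameters $\lambda$ and $0$ and the same initial value differ by at most $\lambda t\log N$ in total variation. On expanders, the heat flow mixes in time $O(\log N)$. If $\lambda(\log N)^2\to0$, the two distance profiles therefore differ by $o(1)$ on that time scale. Lubetzky and Sly \cite{LS} constructed cubic expanders without cutoff, and the absence of cutoff passes between lazy and continuous time by \cite{CS}. These graphs give the required sequence.
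\end{proof}

\section{Examples, distinctions, and further questions}\label{sec:examples}

\subsection{The windows are of the right order}
On the hypercube $\{0,1\}^n$ with unit rates, $q=1$ and $\kappa=\gamma=2$, while $\tmix$ is of order $\log n$. Theorem~\ref{thm:window} gives a bounded window, which is the true order. Here $\gamma\tmix$ is comparable to the logarithm of the degree, so a spectral criterion that loses this logarithm cannot detect the cutoff.

Consider next the walk on $\{0,\dots,n\}$ with rate $2$ upward and rate $1$ downward. Its semigroup is an average of compositions $\phi$ of the maps $x\mapsto\min\{x+1,n\}$ and $x\mapsto\max\{x-1,0\}$. Each such $\phi$ either collapses an edge or translates it. Thus $\Gamma(f\circ\phi)\le\Gamma(f)\circ\phi$, and Jensen's inequality gives $\CD(0,\infty)$. The quantity $\tau$ is bounded, $\tmix$ is of order $n$, and the window is of order $\sqrt n$ \cite[Chapter~18]{LP}. The square root in \eqref{eq:window} is therefore necessary.

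\subsection{What the criterion does and does not determine}
For reversible $\CD(0,\infty)$ chains with $q\tmix$ bounded below, cutoff depends only on the product $\gamma\tmix$. By Remark~\ref{rem:groups}, this includes conjugacy-invariant Cayley graphs of logarithmic degree on arbitrary finite groups. When $q\tmix\to0$, condition \eqref{eq:criterion} is sufficient and of optimal order, but it is not necessary. Random transpositions have cutoff although the ratio in \eqref{eq:criterion} stays bounded.

Three questions remain open here. First, when $q\tmix$ is bounded, \eqref{eq:main} gives only a logarithmic gain in the window, and we do not know the optimal order. Second, symmetric support is used in Lemma~\ref{lem:drift} to bound downward jumps, and chains with one-way edges need a different argument. Third, it is natural to ask whether Theorem~\ref{thm:product} holds under nonnegative entropic curvature in the sense of \cite{EM}. Our proof would require degree-free versions of the local inequalities \eqref{eq:local} under that hypothesis.

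\end{document}
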